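\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\OO}{\mathcal O}
\newcommand{\bt}{{\bf t}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bb}{{\bf b}}
\newcommand{\bk}{{\bf k}}
\newcommand{\st}{\mathfrak s}
\newcommand{\curl}{\operatorname{curl}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity of vortex filaments]{Rigidity of clusters and failure of the strong vortex filament conjecture in the incompressible $3$d Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a thin vortex with a standard core can only follow a curve that is stretched uniformly by its own Biot--Savart field. The vortex filament conjecture, in the strong form known for helices, therefore fails for an open and dense set of closed curves. We also prove that non-collinear clusters of such vortices exist only around circles and helices.
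\end{abstract}

\section{Introduction}

The vorticity $\omega=\curl u$ of an ideal incompressible fluid in $\R^3$ obeys
\begin{equation}\label{euler}
\omega_t=\curl(u\times\omega),\qquad u(x)=\int\omega(x')\times K(x-x')\,dx',\qquad K(x)=\frac{x}{4\pi|x|^3}.
\end{equation}
Da Rios \cite{darios} found formally that a vortex of thickness $\ve$ and circulation $\kappa$, located around a curve $\Gamma$, moves in the time $\tau=|\log\ve|\,t$ by the binormal flow
\begin{equation}\label{bin}
\gamma_\tau=\alpha\,k\,\bb ,
\end{equation}
with $\alpha=\kappa/4\pi$. We write $\bt,\bn,\bb$ for the Frenet frame, $k$ for the curvature and $\lambda$ for the torsion. Jerrard and Seis \cite{js} justified this law for solutions that are assumed to stay concentrated. The {\em vortex filament conjecture} asks whether each smooth solution $\Gamma(\tau)$ of \eqref{bin} is followed by solutions of \eqref{euler}, in the sense that
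\begin{equation}\label{conv}
\omega_\ve\rightharpoonup\kappa\,\delta_{\Gamma(\tau)}\bt\quad\text{as }\ve\to0,\qquad 0\le\tau\le T .
\end{equation}

\medskip
The answer is positive for circles \cite{fraenkel,gjz} and for helices \cite{ddmw2}. Several filaments can also travel together as a {\em cluster}, at mutual distances of order $|\log\ve|^{-1}$. Clusters of rings were built by Ao, Liu and Wei \cite{alw}, and clusters of helices by Guerra and Musso \cite{gm}; see also \cite{amy}.

The constructions in \cite{ddmw2,alw,gm} give much more than \eqref{conv}: the vorticity is described pointwise by a circular profile, and it is nearly tangent to the curve. One would like to produce such solutions without symmetry. For the Gross--Pitaevskii equation, del Pino, Juneman, Musso and Wei \cite{pjmw} have recently glued the planar profile along every smooth embedded closed binormal flow. They list the Euler case as open.

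In this paper we show that the corresponding statement for the Euler equations is false. We first describe the solutions in question.

\medskip
We write $f\lesssim g$ if for every $\eta>0$ there is $C_\eta$ with $|f|\le C_\eta\ve^{-\eta}g$. Thus powers of $|\log\ve|$ are ignored. We write $f=\OO(g)$ if each derivative of $f$, of order zero or higher, is $\lesssim g$. Derivatives in time are taken with respect to $\tau$. Throughout, $\ve$ may run through any sequence tending to $0$.

Curves are smooth and embedded, and satisfy $\gamma(s+L)=\gamma(s)+e$ for a fixed vector $e$. They are {\em closed} if $e=0$ and {\em periodic} otherwise. In the periodic case all fields are $e$-periodic, and integrals other than Biot--Savart integrals are taken over one period.

A family $\omega_\ve$ of smooth solutions of \eqref{euler} on $0\le\tau\le T$ is a {\em system of $N$ filaments} if the following holds. There are curves $\Gamma_j=\Gamma_{\ve,j}(\tau)$ whose parametrizations $\gamma_j(s,\tau)$ converge in $C^\infty$ to those of embedded curves. There is a small radius $\varrho=\varrho_\ve$, with $1\lesssim\varrho$, such that the $\Gamma_j$ are at mutual distance at least $4\varrho$ and $\omega_\ve$ is supported in the tubes of radius $\varrho$ around them. Finally, the circulation $\kappa_j$ of the $j$-th tube has a nonzero limit. In this tube we use a smooth orthonormal frame $(e_1,e_2,\bt)$ and set
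$$
x=\gamma_j(s,\tau)+z,\qquad z=\ve y=\ve(y_1e_1+y_2e_2),\qquad \omega_\ve=\kappa_j\,\ve^{-2}\,\Omega(y,s,\tau).
$$
We extend $\Omega$ by zero and write $\langle y\rangle=1+|y|$. We consider two kinds of cores. In both, $\Omega^0$ denotes a field that is invariant under rotations about $\bt$.

\smallskip\noindent
{\bf (A)} {\em Algebraic cores.} For some $b\in(0,1]$,
\begin{equation}\label{A}
|\Omega|+|\Omega^0|+|\pp_s\Omega^0|\lesssim\langle y\rangle^{-4},\qquad |\Omega-\Omega^0|\lesssim\ve^b\langle y\rangle^{-3},
\end{equation}
and $\langle y\rangle^{-4}\lesssim\Omega\cdot\bt$ for $|y|\le\ve^{-9/10}$.

\smallskip\noindent
{\bf (B)} {\em Smooth, rapidly decaying cores.} We have $\Omega\cdot\bt\ge0$ and, for every $n$,
$$
(1+|y|^2)^n\,\Omega=\OO(1),\qquad (1+|y|^2)^n(\Omega-\Omega^0)=\OO(\ve).
$$

\smallskip
Condition (A) is modelled on the solutions of \cite{gm}. There $\Omega^0$ is the tangent field with the rescaled profile $8(1+|y|^2)^{-2}$, and the relative error is $\lesssim\ve\langle y\rangle$. No derivative of $\Omega$ is assumed to be bounded. Condition (B) covers Gaussian and compactly supported smooth profiles, with arbitrary axial flow and arbitrary dependence on $s$ and $\tau$.

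We say that a core of type (B) has {\em no sheath} if, for some $a\in(0,\frac12)$,
\begin{equation}\label{sheath}
|\Omega|\le\ve^{1+a}\quad\text{wherever}\quad\Omega\cdot\bt\le\ve^{2-a}.
\end{equation}
This holds if the vorticity lies in a cone around the tangent, even one as wide as $|\Omega|\le\ve^{-\theta}\,\Omega\cdot\bt$ with $\theta<1$. It also holds if $|\Omega\times\bt|\lesssim\ve(\Omega\cdot\bt)^\theta$ for some $\theta>0$.

A system is {\em standard} if its cores are all of type (A), or all of type (B) with no sheath. By the {\em strong form} of the conjecture we mean the existence of a standard filament whose curve converges to the given $\Gamma(\tau)$.

The obstruction is the {\em self-stretching} of the curve,
\begin{equation}\label{S}
S_\Gamma(x)=-\frac3{4\pi}\int_\Gamma\frac{\det(\bt,\bt',x-x')\;\bt\cdot(x-x')}{|x-x'|^5}\,dl',\qquad x\in\Gamma,
\end{equation}
where $\bt,\bt'$ are the tangents at $x,x'$. The integrand is bounded. This is the tangential strain of the Biot--Savart field of $\Gamma$. By symmetry it is constant on circles and helices. We prove the following results.

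\begin{theorem}\label{teo1}
Suppose that a standard filament $(N=1)$ exists for $0\le\tau\le T$, with limit curve $\Gamma(\tau)$. Then $S_{\Gamma(\tau)}$ is constant along $\Gamma(\tau)$ for every $\tau\in[0,T]$.
\end{theorem}

\begin{theorem}\label{teo2}
Let $\Gamma(\tau)$ be a closed solution of \eqref{bin}. The strong form of the vortex filament conjecture fails for $\Gamma(\tau)$, on every interval $[0,T]$, in each of the following cases:
\begin{itemize}
\item[(a)] $\Gamma(0)$ belongs to a certain $C^3$-open and $C^\infty$-dense set of closed curves;
\item[(b)] $\Gamma(0)$ is not a circle, but is sufficiently close to the unit circle in $C^{13}$.
\end{itemize}
\end{theorem}

In particular there are analytic counterexamples of every knot type. An explicit one is $(\cos s,\sin s,h\cos2s)$ with small $h\neq0$.

Theorem \ref{teo1} also says what a smooth filament around a generic curve must look like. If its core is of type (B), then for every $a>0$ and all small $\ve$ there are points where $|\omega_\ve\cdot\bt|\le|\kappa|\ve^{-a}$ and yet $|\omega_\ve|>|\kappa|\ve^{-1+a}$. Strong transverse vorticity must appear where the tangential vorticity has essentially vanished.

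\medskip
For clusters we obtain a rigidity theorem with no genericity assumption. Let $\gamma(s,\tau)$ be an arclength solution of \eqref{bin} with $\alpha\ne0$ and $k>0$, and let $P_1,\dots,P_N\in\R^2$ be distinct. A {\em cluster} around $\Gamma(\tau)$ is a system of filaments such that, in $C^\infty$,
\begin{equation}\label{cluster}
\gamma_j\to\gamma,\qquad |\log\ve|\,(\gamma_i-\gamma_j)\to z_{ij}:=\frac{(P_{i,1}-P_{j,1})\,\bn+(P_{i,2}-P_{j,2})\,\bb}{k}.
\end{equation}
The factor $1/k$ is the scaling for which mutual induction can balance self-induction at every point of the curve. The $P_j$ are then expected to solve the balancing equations of \cite{ahlw,alw,gm}, but we shall not need this.

\begin{theorem}\label{teo3}
Suppose that a standard cluster exists around a closed or periodic $\Gamma(\tau)$, and that the numbers $P_{j,2}$ are not all equal. Then $\Gamma(\tau)$ is a circle or a circular helix.
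\end{theorem}

The configurations in \cite{gm} are invariant under $(p_1,p_2)\mapsto(p_1,-p_2)$, so the hypothesis holds unless they lie on the axis of reflection. For example, it holds for the triangular configuration with circulations $1,1,-1$. For such configurations, the clusters of \cite{alw,gm} have no standard counterpart around any other curve.

\medskip
We stress what is not proved. Our results neither prove nor disprove the weak statement \eqref{conv}, since filaments with a sheath may exist. Discontinuous cores are not covered, and we do not classify all the flows \eqref{bin} with constant self-stretching.

\medskip
The proof rests on the behaviour of the outermost layer of vorticity. This layer is too weak to affect the flow, so the Biot--Savart field stretches it at the rate $\kappa S_\Gamma$. If that rate varies along the curve, different cross-sections of the layer acquire different areas and rotate at different speeds. The vortex lines are then wound around the core, far more than (A) or \eqref{sheath} allows. The relative change of area is only of order $|\log\ve|^{-1}$, and it must be detected over a number of turns that is a negative power of $\ve$. We do this with averaged coordinates and two conservation laws in weak form.

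Several ingredients are classical. That area waves keep the core uniform by means of an internal axial flow is due to Moore and Saffman \cite{ms}. Formal compatibility conditions for the core appear in Callegari and Ting \cite{ct} and in Klein and Ting \cite{kt}. The self-stretching of filaments was studied by Klein and Majda \cite{km}, and \eqref{S} is the filament version of Constantin's formula \cite{constantin}. The twisting of vortex lines in a non-uniform core is described by Melander and Hussain \cite{mh}. Gilbert \cite{gilbert} uses action--angle coordinates for slender vortices in a formal setting. We borrow the weak vorticity identity from \cite{js}, and averaging over a fast angle from \cite{kruskal}. We have not found the conditions in Theorems \ref{teo1} and \ref{teo3} in the literature.

\medskip
In Section \ref{sec2} we compute the velocity near the filaments. In Section \ref{sec3} we introduce the averaged coordinates and locate the outer layer. Section \ref{sec4} shows that the stretching is uniform. Theorems \ref{teo1} and \ref{teo3} are proved in Section \ref{sec5}, and Theorem \ref{teo2} in Section \ref{sec6}. The proofs of three lemmas are collected in the Appendix.

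\section{Finding the velocity near the filaments}\label{sec2}

Until the end of Section \ref{sec4} we consider a standard system. We fix one of the curves $\Gamma_j$ and write $\Gamma,\gamma,\kappa$ for $\Gamma_j,\gamma_j,\kappa_j$. We set
$$
\ell=|\gamma_s|,\qquad \pp_l=\ell^{-1}\pp_s,\qquad \bk=\pp_l\bt,\qquad d=\ve^{1/8},
$$
and denote by $(e_r,e_\theta)$ the polar frame of the normal plane. We may assume that $\Omega^0$ vanishes outside the tube. In case (B) we take for $\Omega^0$ the angular average of $\Omega$, and then \eqref{A} holds with $b=1$.

Let $u_\Gamma$ be the Biot--Savart field of $\delta_\Gamma\bt$, and let $u_*=\sum_i\kappa_iu_{\Gamma_i}$. On $\Gamma$ we define
$$
w^{\Gamma_i}=\int_{\Gamma_i}\bt\cdot\big(\bt'\times K(\gamma-x')\big)\,dl',\qquad
q^{\Gamma_i}=\int_{\Gamma_i}\bk\cdot\big(\bt'\times K(\gamma-x')\big)\,dl',
$$
and we set $w=\sum_i\kappa_iw^{\Gamma_i}$ and $q=\sum_i\kappa_iq^{\Gamma_i}$.

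If $x'\in\Gamma$ is at arclength $h$ from $\gamma(s)$, Taylor's formula gives
\begin{equation}\label{taylor}
\bt'\times(\gamma-x')=\tfrac12h^2\,\bt\times\bk+O(|h|^3),\qquad \det(\bt,\bt',\gamma-x')=O(h^4).
\end{equation}
So both integrands are bounded, and smooth on each side of $h=0$. Hence $w,q=\OO(1)$. The first integrand is Lipschitz, and differentiating it we find
\begin{equation}\label{wq}
\pp_lw^\Gamma-q^\Gamma=S_\Gamma .
\end{equation}

The next two lemmas are proved in the Appendix. In this section a bar denotes the average over a circle $|z|=$ const in a normal plane.

\begin{lemma}\label{curve}
For small $z\ne0$, with $C$ independent of $\ve$,
\begin{gather}
\Big|u_\Gamma-\frac{e_\theta}{2\pi|z|}\Big|\le C\big|\log|z|\big|,\label{c1}\\
|\bt\cdot u_\Gamma-w^\Gamma|+|\bk\cdot\overline{u_\Gamma}-q^\Gamma|\le C|z|\,\big|\log|z|\big|.\label{c2}
\end{gather}
The bound \eqref{c1} also holds for the derivatives of the difference with respect to $\pp_s$, $\pp_\tau$ and $|z|\pp_z$.
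\end{lemma}

The fields of the other curves are $\OO(1)$ in the tube of $\Gamma$. Hence, for $\ve\le|z|\le\varrho$,
\begin{equation}\label{c3}
\Big|u_*-\frac{\kappa e_\theta}{2\pi|z|}\Big|\lesssim1,\qquad |\bt\cdot u_*-w|+|\bk\cdot\overline{u_*}-q|\lesssim|z| .
\end{equation}
Inside the core the velocity is described by
$$
v(y,s,\tau)=\frac\kappa{2\pi}\int_{\R^2}\frac{\Omega^0(y',s,\tau)\times(y-y')}{|y-y'|^2}\,dy' .
$$
This field is invariant under rotations about $\bt$. It satisfies $v\cdot e_r=0$ and $|v|\lesssim\langle y\rangle^{-1}$.

\begin{lemma}\label{core}
For every vector field $\varphi$ of class $C^1$,
\begin{equation}\label{flat}
\Big|\int\omega\cdot\varphi\,dx-\sum_i\kappa_i\int_{\Gamma_i}\varphi\cdot\bt\,dl\Big|\lesssim\ve\|\varphi\|_{C^1}.
\end{equation}
In the tube of $\Gamma$ we have
\begin{equation}\label{near}
|u-\ve^{-1}v|\lesssim1+\frac{\ve^b}{\ve+|z|},\qquad |u-u_*|\lesssim\frac\ve{|z|^3}\quad\text{if }|z|\ge\ve^{1/2}.
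\end{equation}
In case {\rm(B)}, $u-\ve^{-1}v=\OO(1)$ as a function of $(y,s,\tau)$.
\end{lemma}

The binormal velocity of $\Gamma$ depends on the core. The next result shows that its velocity along $\bk$ does not.

\begin{prop}\label{normal}
As $\ve\to0$, $\gamma_t\cdot\bk-q\to0$ uniformly in $(s,\tau)$.
\end{prop}

\begin{proof}
Let $f=\gamma_t\cdot\bk-q$, which is $\OO(1)$. Let $\chi$ be a cut-off function equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Set
$$
\varphi=-\chi(|z|/\varrho)\,f\,(z\cdot\bk)\,\bt,\qquad V=\curl\varphi .
$$
On $\Gamma$ we have
$$
\varphi=0,\qquad \varphi_t=f\,(\gamma_t\cdot\bk)\,\bt,\qquad V=f\,\bt\times\bk,\qquad \nabla V:\bt\otimes\bt=0 .
$$
Equation \eqref{euler} gives $\frac d{dt}\int\omega\cdot\varphi=\int\omega\cdot\varphi_t+\int\nabla V:u\otimes u$. Integrating in time and using \eqref{flat}, we get
\begin{equation}\label{weak}
\int_0^T\Big[\kappa\int_\Gamma f\,\gamma_t\cdot\bk\,dl+\int\nabla V:u\otimes u\,dx\Big]d\tau\lesssim\ve .
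\end{equation}

In the region $|z|<d$ we replace $u$ by $\ve^{-1}v$, and we replace $\nabla V$ and the volume element by their values on $\Gamma$. By \eqref{near} the error is $\lesssim d+\ve^b$. The integral of $v\otimes v$ over a normal disc is a combination of the identity and $\bt\otimes\bt$. Both are orthogonal to $\nabla V$ on $\Gamma$, so the main term vanishes.

In the region $|z|>d$ we replace $u$ by $u_*$, with an error $\lesssim\ve d^{-2}$. Since $u_*$ is free of divergence and curl there,
$$
\int_{|z|>d}\nabla V:u_*\otimes u_*=-\int_{|z|=d}\Big[(V\cdot u_*)(u_*\cdot e_r)-\tfrac12|u_*|^2\,V\cdot e_r\Big].
$$
Write $u_*=\kappa e_\theta/(2\pi d)+u_1$, so that $|u_1|\lesssim1$. Up to terms that are $\lesssim1$, the bracket equals
$$
\frac{\kappa}{2\pi d}\,\bt\cdot(u_1\times V)-\frac{\kappa^2}{8\pi^2d^2}\,V\cdot e_r .
$$
The last term has zero integral, because $V$ is divergence free. So the surface integral, with its minus sign, equals $-\kappa\int_\Gamma f\,\bk\cdot\overline{u_*}\,dl$ up to an error $\lesssim d$.

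By \eqref{c3} and \eqref{weak}, $\int_0^T\!\int_\Gamma f^2\lesssim d+\ve^b$. Since $f=\OO(1)$, it follows that $f\to0$ uniformly.
\end{proof}

We finally introduce
\begin{equation}\label{defs}
B^0=\frac{w-\gamma_t\cdot\bt}{\ell},\qquad \st=\pp_lw-\gamma_t\cdot\bk .
\end{equation}
Both are $\OO(1)$. Since $\ell_t=\bt\cdot\gamma_{ts}$, they satisfy
\begin{equation}\label{length}
\ell_t+(\ell B^0)_s=\ell\,\st .
\end{equation}
Thus $\st$ is the rate of stretching of $\Gamma$ when its points move with tangential velocity $w$.

\section{Choice of the coordinates and construction of the passive region}\label{sec3}

We work at distances of order $\delta$ from $\Gamma$, where
$$
\delta=\ve^{1/8}\quad\text{in case (A)},\qquad \delta=\ve\quad\text{in case (B)}.
$$
We use the coordinates $(r,\theta,s)$ with $z=\delta r\,e_r$, in the region $1/(2R)\le r\le2R$. The number $R\lesssim1$ is chosen as follows.

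In case (A), let $C_\ve\ge 2$ be the smallest constant such that $|\Omega|\le C_\ve\langle y\rangle^{-4}$ everywhere and $\langle y\rangle^{-4}\le C_\ve\,\Omega\cdot\bt$ for $|y|\le\ve^{-9/10}$. We take $R$ to be a large fixed multiple of $C_\ve$.

In case (B), $R\ge2$ is the smallest number such that $|\Omega|\le\ve^{10}\langle y\rangle^{-4}$ for $|y|\ge R/2$, and $8\pi\sup|\Omega|\le R^2$.

The fraction of the circulation carried outside radius $r$ is
$$
\mu_0(r,s,\tau)=\int_{|y|>\delta r/\ve}\Omega\cdot\bt\,dy .
$$

\subsection{Averaged coordinates}
Let $X=(\dot r,\dot\theta,\dot s)$ be the fluid velocity in these moving coordinates, where dots are derivatives in $t$. It is determined by $u=x_t+\dot r\,x_r+\dot\theta\,x_\theta+\dot s\,x_s$, where
\begin{equation}\label{xs}
x_s=\ell(1-\bk\cdot z)\,\bt+(\pp_se_1\cdot e_2)\,|z|\,e_\theta,\qquad x_t=\gamma_t+\OO(\delta).
\end{equation}
We compare $X$ with a model field $X_0$.

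In case (A), $X_0$ is the field obtained from $u_*$ in place of $u$. By \eqref{near}, $|X-X_0|\lesssim\ve\delta^{-4}=\delta^4$. We set $\nu=\kappa/(2\pi r^2)$.

In case (B) we have $v\cdot e_\theta=\kappa(1-\mu_0)/(2\pi r)$. Fix a smooth function $H\ge\frac12$ with $H(\mu)=1-\mu$ for $\mu\le\frac14$. We obtain $X_0$ from $X$ by replacing $1-\mu_0$ by $H(\mu_0)$ in this term. Thus $X_0=X$ where $\mu_0\le\frac14$. We set $\nu=\kappa H(\mu_0)/(2\pi r^2)$.

By Lemmas \ref{curve} and \ref{core}, in both cases $X_0$ has the form
\begin{equation}\label{fast}
\delta^2\dot r=\OO(\delta),\qquad \delta^2\dot\theta=\nu+\OO(\delta),\qquad \delta\dot s=\beta+\OO(\delta).
\end{equation}
Here $\nu$ and $\beta$ do not depend on $\theta$, and $\nu,\ 1/\nu,\ \beta$ are $\OO(1)$. The following lemma is proved in the Appendix.

\begin{lemma}\label{average}
There are time-dependent coordinates
$$
I=r+\OO(\delta),\qquad \vartheta=\theta+\OO(\delta),\qquad \sigma=s+\OO(\delta^2),
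$$
covering the region $1/R\le I\le R$, in which
$$
X_0=\bar X+\OO(\delta^3),\qquad \bar X=A\,\pp_I+\delta^{-2}\bar\nu\,\pp_\vartheta+B\,\pp_\sigma .
$$
The coefficients do not depend on $\vartheta$. They satisfy $A,B=\OO(\delta^{-1})$ and $\bar\nu=\nu+\OO(\delta)$.
\end{lemma}

In these coordinates the volume element is $\delta^2(I\ell+\OO(\delta))\,dI\,d\vartheta\,d\sigma$. We denote by $\rho=I\ell+\OO(\delta)$ the average in $\vartheta$ of the factor in parentheses.

Let $\mathcal C(I,\sigma,\tau)$ be the closed curve along which only $\vartheta$ varies, and set
$$
\mu(I,\sigma,\tau)=1-\frac1\kappa\oint_{\mathcal C(I,\sigma,\tau)}u\cdot dx .
$$

\subsection{The passive region}
We now find a layer that contains some vorticity, but too little to change the velocity.

\begin{lemma}\label{passive}
There are a constant $c\in(0,1]$, numbers $m=m_\ve>0$ and $M=M_\ve\ge4m$, and a relatively open set
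$$
Z=\{(I,\sigma,\tau):\ I_*(\sigma,\tau)<I\le R\},\qquad 1/R\le I_*<R,
$$
with the following properties.
\begin{itemize}
\item[(i)] $\mu<m$ at $I=R$, and $\mu>2M$ on $\bar Z\setminus Z$.
\item[(ii)] For all $(\sigma,\tau)$, the set $\{I>I_*:\ 2m\le\mu\le M\}$ has measure $\gtrsim1$.
\item[(iii)] On the curves $\mathcal C$ over $Z$ we have $|\omega|\lesssim\delta^{c-3}m$ and $|X-\bar X|\lesssim\delta^3$.
\item[(iv)] In $Z$,
\begin{gather}
|\rho_t+(\rho A)_I+(\rho B)_\sigma|\lesssim\delta^3,\label{cont}\\
|B-B^0|+\Big|\pp_I\frac1{\bar\nu}-\frac{4\pi\rho}{\kappa\ell}\Big|\lesssim\delta^c .\label{BB}
\end{gather}
\end{itemize}
\end{lemma}

\begin{proof}
We first reduce (iv) to three facts, which we require near the curves $\mathcal C$ over $Z$: the field $X_0$ preserves volume; the function $\nu-\kappa/(2\pi r^2)$ and its $r$-derivative are $\lesssim\delta^c$; and the velocity that defines $X_0$ has tangential component $w$, up to an error $\lesssim\delta^c$.

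Indeed, \eqref{cont} is then the average in $\vartheta$ of the continuity equation. The second bound in \eqref{BB} follows from $\rho=I\ell+\OO(\delta)$. By \eqref{xs}, the $s$-component of $X_0$ satisfies $|\dot s-B^0|\lesssim\delta^c$. Writing $s=\sigma+\delta^2h$ with $h=\OO(1)$, we also have $\dot s=B+\bar\nu h_\vartheta+\OO(\delta)$. Averaging in $\vartheta$ gives the first bound in \eqref{BB}.

\smallskip
{\em Case} (A). We take $c=1$, $m=\ve^2\delta^{-2}$, $M=4m$ and $I_*=1/R$. The three facts hold by the definition of $X_0$ and \eqref{c3}. By \eqref{A}, $|\omega|\lesssim\delta^{-2}m$, which gives (iii).

The curve $\mathcal C$ and the circle $\{r=I,\ s=\sigma\}$ bound a strip of area $\lesssim\delta^3$. By Stokes' theorem, $|\mu-\mu_0(I,\sigma,\tau)|\lesssim\delta m$. Condition (A) gives
$$
\frac{m}{C\,C_\ve\,r^2}\le\mu_0\le\frac{C\,C_\ve\,m}{r^2}
$$
for a fixed constant $C$. Here the region $|y|>\ve^{-9/10}$ contributes $\lesssim\ve^{9/5}$, which is negligible because $m=\ve^{7/4}$. So (i) follows from the choice of $R$. Finally $|\mu_I|\lesssim\delta^2\sup|\omega|\lesssim m$, and this gives (ii).

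\smallskip
{\em Case} (B). We use the following observation. Fix $p,\eta>0$, and suppose that $\mu_0(r,s,\tau)\le\ve^p$ for some $r\in[1/R,2R]$. Then, for the same $s$ and $\tau$,
\begin{equation}\label{thin}
\Omega\cdot\bt\lesssim\ve^p\quad\text{for }|y|\ge r-\ve^\eta,\qquad \mu_0(r-\ve^\eta,s,\tau)\lesssim\ve^p .
\end{equation}
To see this, note that $\Omega\cdot\bt\ge0$ has $L^1$ norm at most $\ve^p$ on $\{|y|>r\}$, and that it is $\OO(1)$. By interpolation, each of its $y$-derivatives is $\lesssim\ve^p$ on that set. Taylor's formula of order greater than $p/\eta$ extends the bound to $|y|\ge r-\ve^\eta$.

With $a$ as in \eqref{sheath}, we take
$$
m=\ve^{2+a/2},\qquad M=\ve^2,\qquad c=\min\{a/2,1/8\},\qquad Z=\{\mu_0(I,\sigma,\tau)<\ve^{2-a/2}\}.
$$
The set $Z$ has the required form, because $\mu_0$ is nonincreasing in $r$, $\mu_0(1/R)\ge\frac12$ and $\mu_0(R/2)\lesssim\ve^{10}$.

Let $(I,\sigma,\tau)\in\bar Z$, and consider the points with $|y|\ge I-\ve^{1/2}$ and $|s-\sigma|\lesssim\ve^2$. These include a neighbourhood of $\mathcal C$. By \eqref{thin} and $\pp_s\Omega=\OO(1)$, at these points both $\Omega\cdot\bt$ and $\mu_0$ are at most $\ve^{2-a}$. Hence $X_0=X$ there, and \eqref{sheath} gives
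\begin{equation}\label{small}
|\omega|\lesssim\ve^{-1+a}.
\end{equation}
This proves (iii) and the first two facts.

For the third fact we integrate the identity
$$
\pp_{|z|}(u\cdot x_s)=\pp_s(u\cdot e_r)+\omega\cdot(e_r\times x_s)
$$
along the ray from a point of $\mathcal C$ to $|z|=d$. Since $v\cdot e_r=0$, Lemma \ref{core} gives $\pp_s(u\cdot e_r)\lesssim1$. By \eqref{small} and the choice of $R$, the last term contributes $\lesssim\ve^a$. Along the ray, $|z|\,u\cdot e_\theta$ differs from $\kappa/2\pi$ by $\lesssim\mu_0+d$. At $|z|=d$ we have $|\bt\cdot u-w|\lesssim d$, by \eqref{c3} and \eqref{near}. In view of \eqref{xs}, we obtain $|\bt\cdot u-w|\lesssim\ve^a+d$ on $\mathcal C$.

It remains to prove (i) and (ii). The curve $\mathcal C$ and its projection on the plane $s=\sigma$ bound a strip of area $\lesssim\ve^3$. By \eqref{small}, the flux through this strip is $\lesssim\ve^{2+a}$. The projection lies between the circles of radii $I\pm\ve^{1/2}$. Therefore, in $\bar Z$,
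\begin{equation}\label{sandwich}
\mu_0(I+\ve^{1/2})-o(m)\le\mu\le\mu_0(I-\ve^{1/2})+o(m).
\end{equation}
In particular $\mu<m$ at $I=R$. On $\bar Z\setminus Z$ we have $\mu_0(I)=\ve^{2-a/2}$, so \eqref{thin} forces $\mu_0(I+\ve^{1/2})\ge\ve^{2-a/4}$. This proves (i).

Finally, choose $r_2<r_1$ with $\mu_0(r_2)=M/2$ and $\mu_0(r_1)=4m$. By \eqref{thin}, for every $\eta>0$ we have $r_1-r_2\ge\ve^\eta$ once $\ve$ is small. By \eqref{sandwich}, $2m\le\mu\le M$ on $[r_2+\ve^{1/2},\,r_1-\ve^{1/2}]$. This proves (ii).
\end{proof}

\section{Estimate of the stretching}\label{sec4}

This section contains the main estimate. Let $\st_0(\tau)$ be the mean of $\st$ over $\Gamma$ with respect to arclength.

\begin{prop}\label{main}
As $\ve\to0$, $\st-\st_0\to0$ uniformly in $(s,\tau)$.
\end{prop}

\begin{proof}
We write $\mathcal D=\pp_t+A\pp_I+B\pp_\sigma$ and $\{f,g\}=f_Ig_\sigma-f_\sigma g_I$. Integrals are taken in the variables $I,\sigma,\tau$.

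\smallskip
{\em Step 1. The averaged vorticity equation.} Let $u^\flat=u\cdot dx$ and $\varpi=du^\flat$, written in the coordinates $(I,\vartheta,\sigma)$. By \eqref{euler}, the form $\pp_tu^\flat+i_X\varpi$ is exact.

The vectors $x_I$ and $x_\vartheta$ are $\lesssim\delta$, and $x_\sigma\lesssim1$. So by Lemma \ref{passive}(iii), all components of $\varpi$ are $\lesssim\delta^{c-2}m$ over $Z$. The average of $\varpi$ in $\vartheta$ has the form
$$
-\frac\kappa{2\pi}\,d\mu\wedge d\vartheta+\zeta\,dI\wedge d\sigma .
$$
Let $E$ be the average of $i_{X-\bar X}\varpi$. In $Z$ we then have
\begin{equation}\label{sizes}
|\mu_I|+|\mu_\sigma|+|\zeta|\lesssim\delta^{c-2}m,\qquad |E|\lesssim\delta^{c+1}m .
\end{equation}
Averaging the $d\vartheta$-component of $\pp_tu^\flat+i_X\varpi$ gives
\begin{equation}\label{kelvin}
|\mathcal D\mu|\lesssim\delta m\quad\text{in }Z.
\end{equation}
Averaging the $dI\wedge d\sigma$-component of $\pp_t\varpi+d\,i_X\varpi=0$ gives
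\begin{equation}\label{twist}
\zeta_t+(\zeta A)_I+(\zeta B)_\sigma+\frac{\kappa}{2\pi\delta^2}\{\bar\nu,\mu\}=\pp_\sigma E_I-\pp_IE_\sigma .
\end{equation}

Fix a smooth nonincreasing function $F$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. In $Z$ define
$$
p=F(\mu/M),\qquad g=G(\mu):=F(\mu/M)-F(\mu/m),
$$
and extend both by zero. They are smooth by Lemma \ref{passive}(i). At $I=R$ we have $p=1$ and $g=0$. Moreover $0\le g\le1$, and $|\mathcal Dp|+|\mathcal Dg|\lesssim\delta$ by \eqref{kelvin}.

The rescaled volume of the layer, per unit of $\sigma$, is
$$
D(\sigma,\tau)=\int g\,\rho\,dI .
$$
By Lemma \ref{passive}(ii),
\begin{equation}\label{lower}
1\lesssim D\lesssim1 .
\end{equation}

\smallskip
{\em Step 2. The radial drift.} We claim that
\begin{equation}\label{drift}
\iiint_Z|A|\lesssim1 .
\end{equation}
Let $Q(\sigma,\tau)$ be the value of $\rho A$ at $I=R$. Multiply \eqref{cont} by $p\,\chi(\sigma,\tau)$ and integrate by parts. Since $|B|\lesssim1$ in $Z$, we obtain $\iint Q\chi\lesssim\|\chi\|_{C^1}$. We choose $\chi=Q$. Because $Q=\OO(\delta^{-1})$, interpolation gives, for every $\eta\in(0,1)$,
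$$
\|Q\|_{L^2}^2\lesssim\|Q\|_{C^1}\lesssim\delta^{-\eta}\|Q\|_{L^2}^{1-\eta}.
$$
Hence $\|Q\|_{L^2}\lesssim1$.

Next let $\Psi=\int_I^R\rho B\,dI'$. Integrating \eqref{cont} in $I$, we find $|\rho A-Q-\Psi_\sigma|\lesssim1$ in $Z$. We know that $\Psi=\OO(\delta^{-1})$ everywhere and that $|\Psi|\lesssim1$ in $Z$.

Fix $I,\tau$ and $\eta>0$, and cut the period in $\sigma$ into intervals of length about $\delta^\eta$. On each interval, $\Psi$ is within distance $1$ in $C^1$ of a Taylor polynomial $\mathcal P$ of fixed degree $n=n(\eta)$. A polynomial of degree $n$ takes each value at most $n$ times, unless it is constant. Therefore $\int_{\{|\mathcal P|\le h\}}|\mathcal P'|\le2nh$ for every $h>0$. Summing over the intervals, we see that the integral of $|\Psi_\sigma|$ over the slice of $Z$ is $\lesssim\delta^{-\eta}$. Since $\eta$ is arbitrary and $1\lesssim\rho$, \eqref{drift} follows.

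\smallskip
{\em Step 3. Two identities for $D$.} Let $\chi(\sigma,\tau)=\OO(1)$ vanish at $\tau=0$ and $\tau=T$. Multiplying \eqref{cont} by $g\chi$ and using \eqref{BB}, we get
\begin{equation}\label{one}
\iint D\,(\chi_t+B^0\chi_\sigma)\lesssim\delta^c .
\end{equation}
This says that the layer is carried along by the velocity $B^0$.

Next we multiply \eqref{twist} by $\varphi=\chi\,\bar\nu^{-2}G'(\mu)$, extended by zero outside $Z$. By \eqref{sizes} and \eqref{kelvin},
$$
|\mathcal D\varphi|\lesssim\frac{1+|A|}m,\qquad |\varphi_I|+|\varphi_\sigma|\lesssim\frac1{\delta^2m}.
$$
Also $\varphi\,\{\bar\nu,\mu\}=\chi\,\{g,1/\bar\nu\}$. Integrating by parts and using \eqref{sizes} and \eqref{drift}, we find
$$
\iiint\chi\,\{g,1/\bar\nu\}\lesssim\delta^2\iiint\Big(|\zeta|\,|\mathcal D\varphi|+|E|\,\big(|\varphi_I|+|\varphi_\sigma|\big)\Big)\lesssim\delta^c .
$$
The left-hand side equals $\iiint g\,\chi_\sigma\,\pp_I(1/\bar\nu)$. By \eqref{BB} we conclude that
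\begin{equation}\label{two}
\iint\frac D\ell\,\chi_\sigma\lesssim\delta^c .
\end{equation}
This says that the cross-sections of the layer all have the same area, in a weak sense.

\smallskip
{\em Step 4. Conclusion.} Let $h(\tau)=\tau^2(T-\tau)^2$, and set
$$
\chi=h\,(\st-\st_0),\qquad \psi=\ell\,(\chi_t+B^0\chi_\sigma).
$$
Then $\psi=\OO(1)$, and $\psi$ vanishes at $\tau=0,T$. Since $\int\ell\chi\,d\sigma=0$, identity \eqref{length} shows that the mean of $\psi$ in $\sigma$ is
$$
\psi_0(\tau)=-\frac hL\int_\Gamma(\st-\st_0)^2\,dl .
$$
By \eqref{one}, $\iint(D/\ell)\,\psi\lesssim\delta^c$. By \eqref{two}, applied to a primitive of $\psi-\psi_0$, also $\iint(D/\ell)(\psi-\psi_0)\lesssim\delta^c$. Subtracting and using \eqref{lower}, we obtain
$$
\int_0^Th(\tau)\int_\Gamma(\st-\st_0)^2\,dl\,d\tau\lesssim\delta^c .
$$
The Lipschitz constant of $\st-\st_0$ is $\lesssim1$, and $\delta^c$ is a positive power of $\ve$. Hence $\st-\st_0\to0$ uniformly for $\tau\in[0,T]$.
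\end{proof}

\section{The reduced problem}\label{sec5}

We now pass to the limit in Proposition \ref{main}.

\begin{proof}[Proof of Theorem \ref{teo1}]
For $N=1$, \eqref{wq} and \eqref{defs} give
$$
\kappa\,S_{\Gamma_{\ve,1}}=\st+(\gamma_t\cdot\bk-q).
$$
By Propositions \ref{normal} and \ref{main}, the right-hand side differs from a function of $\tau$ by a quantity that tends to zero uniformly. By \eqref{taylor} and dominated convergence, $S_{\Gamma_{\ve,1}}$ converges to the self-stretching of the limit curve. The latter is therefore constant in $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo3}]
Here $\gamma,\bt,\bn,\bb,k,\lambda$ refer to the limit curve, and primes are derivatives in $s$. Let $w_i$ and $\st_i$ be the functions $w$ and $\st$ of the $i$-th filament. We use the Da Rios equations, which follow from \eqref{bin}:
\begin{equation}\label{darios}
k_\tau=-\alpha(2k'\lambda+k\lambda'),\qquad \lambda_\tau=\alpha\Big(\frac{k''}k-\lambda^2+\frac{k^2}2\Big)',\qquad \bn\cdot\bb_\tau=-\alpha\Big(\frac{k''}k-\lambda^2\Big).
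\end{equation}

We first find the limit of $w_i$. For $j\ne i$, let $\gamma_j(s^*)$ be the point of $\Gamma_j$ nearest to $\gamma_i(s)$. Since $z_{ij}\perp\bt$, we have $s^*-s=o(|\log\ve|^{-1})$. Hence
$$
|\log\ve|\big(\gamma_i(s)-\gamma_j(s^*)\big)\to z_{ij},\qquad |\log\ve|\big(\bt_i(s)-\bt_j(s^*)\big)\to z_{ij}'-(\bt\cdot z_{ij}')\,\bt .
$$
By \eqref{cluster}, the last vector equals $-(k'/k)z_{ij}+\lambda\,\bt\times z_{ij}$. Applying Lemma \ref{curve} to $\Gamma_j$, we get
$$
\bt_i\cdot u_{\Gamma_j}(\gamma_i)\to w^\Gamma+\frac{z_{ij}'\cdot(\bt\times z_{ij})}{2\pi|z_{ij}|^2}=w^\Gamma+\frac\lambda{2\pi}.
$$
The contribution of $\Gamma_i$ itself tends to $w^\Gamma$. So each $w_i$ converges uniformly, and, with $\kappa_j$ now denoting the limit circulations,
\begin{equation}\label{lim1}
w_i-w_j\to\frac{\kappa_j-\kappa_i}{2\pi}\,\lambda .
\end{equation}

Next, $\pp_t\gamma_i\cdot\bk_i-\pp_t\gamma_j\cdot\bk_j$ converges to the first variation of $\gamma_\tau\cdot\bk$ in the direction $z_{ij}$. This variation is
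$$
k\,\bn\cdot\pp_\tau z_{ij}+\alpha k\,\bb\cdot z_{ij}'' .
$$
We evaluate it with \eqref{darios} and the Frenet equations. For the direction $\bn/k$ we find
$$
-\frac{k_\tau}k+\alpha\Big(\lambda'-\frac{2k'\lambda}k\Big)=2\alpha\lambda' .
$$
For the direction $\bb/k$ we find
$$
-\alpha\frac{k''}k+\alpha k\Big(\frac1k\Big)''=-2\alpha\Big(\frac{k'}k\Big)' .
$$
Write $P_i-P_j=(p_1,p_2)$. Together with \eqref{defs} and \eqref{lim1}, this shows that, in the sense of distributions,
$$
\st_i-\st_j\to\Big[\Big(\frac{\kappa_j-\kappa_i}{2\pi}-2\alpha p_1\Big)\lambda+2\alpha p_2\frac{k'}k\Big]' .
$$
By Proposition \ref{main} the limit does not depend on $s$. By periodicity it vanishes. We choose $i,j$ with $p_2\ne0$, and conclude that for some constant $C$ the function
$$
k'/k+C\lambda
$$
depends on $\tau$ only.

Suppose first that $C=0$. Periodicity gives $k'=0$. By the first equation in \eqref{darios}, $\lambda'$ does not depend on $s$, so $\lambda'=0$.

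Suppose now that $C\neq0$. Then $\lambda=c_0(\tau)+c_1k'/k$ with a constant $c_1\ne0$. The mean in $s$ of the second equation in \eqref{darios} shows that $c_0$ is constant. Set $h=k^2$ and $\mathfrak D=\pp_\tau+2\alpha c_0\pp_s$. Substituting $\lambda$ in the first two equations of \eqref{darios}, we obtain
$$
\mathfrak Dh=-\alpha c_1h'',\qquad (1+c_1^2)\,k''+\tfrac12k^3=c_2(\tau)\,k .
$$
The second relation integrates to $h'^2=\mathcal Q(h)$. Here $\mathcal Q$ is a cubic polynomial whose coefficients depend smoothly on $\tau$, and whose leading coefficient is the constant $c_3=-(1+c_1^2)^{-1}$.

Where $h'\ne0$ we have $h''=\frac12\mathcal Q_h$. Applying $\mathfrak D$ to $h'^2=\mathcal Q(h)$ then gives
$$
\alpha c_1\big(\tfrac12\mathcal Q_h^2-\mathcal Q\,\mathcal Q_{hh}\big)=\mathcal Q_\tau .
$$
If $h$ is not constant in $s$ at some time, this is an identity between polynomials in $h$. But the left side has leading term $-\frac32\alpha c_1c_3^2h^4$, while the right side has degree at most two. Hence $k'=0$, and $\lambda=c_0$.

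In both cases the curvature and the torsion are constant along the curve. So $\Gamma(\tau)$ is a circle or a circular helix.
\end{proof}

\section{The self-stretching of closed curves}\label{sec6}

In this section we prove Theorem \ref{teo2}. For any parametrization, Taylor's formula with integral remainder gives
\begin{multline*}
\det\big(\gamma'(s),\gamma'(s+h),\gamma(s)-\gamma(s+h)\big)\\
=\frac{h^4}2\det\Big(\gamma'(s),\int_0^1\gamma''(s+xh)\,dx,\int_0^1x(1-x)\gamma'''(s+xh)\,dx\Big).
\end{multline*}
It follows that $\gamma\mapsto S_\Gamma\circ\gamma$ is a smooth map from closed $C^3$ embeddings to $C^0$.

\begin{proof}[Proof of Theorem \ref{teo2}{\rm(a)}]
The set of curves with non-constant self-stretching is open in $C^3$. By Theorem \ref{teo1}, it suffices to show that it is dense.

Suppose instead that $S$ is constant on every curve in some $C^\infty$-open set. This set contains a curve with a point where $k\lambda\ne0$. We parametrize that curve by arclength, with this point at $s=0$, and perturb it by $f\bn$ with $f$ supported near $s=0$.

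Away from the support of $f$, the Biot--Savart field changes to first order by the field of a line of dipoles with density $f\,\bn\times\bt=-f\bb$. So for $s$ outside the support, the variation of $S(s)$ is a fixed nonzero multiple of $\int\mathcal K(s,s')f(s')\,ds'$, where
$$
\mathcal K(s,s')=-\frac{6(\bb'\cdot\bt)(\bt\cdot x)+3\,\bb'\cdot x}{|x|^5}+\frac{15(\bb'\cdot x)(\bt\cdot x)^2}{|x|^7}.
$$
Here $x=\gamma(s)-\gamma(s')$, $\bt=\bt(s)$ and $\bb'=\bb(s')$.

The variation cannot depend on $s$. Letting $f$ concentrate at $0$, we find that $\mathcal K(s,0)$ is independent of $s\ne0$. On the other hand, for $s'=0$ and small $s$,
$$
\bb'\cdot x=\tfrac16k\lambda s^3+O(s^4),\qquad \bb'\cdot\bt=\tfrac12k\lambda s^2+O(s^3).
$$
Hence $\mathcal K(s,0)=-k\lambda\,s^3|s|^{-5}+O(|s|^{-1})$, which is unbounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}{\rm(b)}]
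Suppose that a standard filament exists. We show that $\Gamma(0)$ is a circle. We may take $\alpha=1$.

By the implicit function theorem, after a rigid motion and a dilation $\Gamma(0)$ is the curve
$$
\big((1+\xi(s))\cos s,\ (1+\xi(s))\sin s,\ \zeta(s)\big),
$$
where $\xi$ and $\zeta$ are small in $H^{12}$ and have no Fourier modes $0,\pm1$.

Let $\Phi(\xi,\zeta)$ be the pair $(S,\pp_\tau S)$ at $\tau=0$, with the means in $s$ subtracted. Since $\pp_\tau S$ is the derivative of $S$ in the direction $k\bb$, the map $\Phi$ is smooth from $C^5$ to $C^0$. Clearly $\Phi(0,0)=0$, and $\Phi(\xi,\zeta)=0$ by Theorem \ref{teo1}.

We compute the linearization of $\Phi$ at $0$. Planar curves have $S=0$, so the linearization of $S$ does not involve $\xi$. To first order, the determinant in \eqref{S} at the parameters $s$ and $s+h$ is
$$
\sin h\,\big(\zeta(s)-\zeta(s+h)\big)+(1-\cos h)\big(\zeta'(s)+\zeta'(s+h)\big).
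$$
On the circle, $\bt\cdot(x-x')=-\sin h$ and $|x-x'|=2\sin(h/2)$. For $\zeta=e^{ins}$, the part of the determinant that is odd in $h$ equals
$$
-(1-\cos h)^2F_n'(h)\,e^{ins},\qquad F_n(h)=\frac{\sin^2(nh/2)}{\sin^2(h/2)}.
$$
So the linearization of $S$ multiplies $e^{ins}$ by
$$
\sigma_n=-\frac3{16\pi}\int_0^{2\pi}\cos\frac h2\,F_n'(h)\,dh=\frac3{32\pi}\int_0^{2\pi}\sin\frac h2\,\big(n^2-F_n(h)\big)\,dh .
$$
We have $F_n\le\min\{n^2,\sin^{-2}(h/2)\}$, and $F_n\not\equiv n^2$ for $|n|\ge2$. Hence $\inf_{|n|\ge2}\sigma_n>0$.

Under \eqref{bin} the circle is only translated, and the vertical perturbation satisfies $\zeta_\tau=-(\xi+\xi'')$ to first order. Thus the linearization of $\Phi$ acts on Fourier coefficients by
$$
(\xi_n,\zeta_n)\mapsto\big(\sigma_n\zeta_n,\ \sigma_n(n^2-1)\xi_n\big).
$$
It is bounded below in $L^2$ on the modes $|n|\ge2$. Since $\Phi(\xi,\zeta)=0$, we obtain
$$
\|(\xi,\zeta)\|_{L^2}\le C\|(\xi,\zeta)\|_{C^5}^2\le C\|(\xi,\zeta)\|_{L^2}\,\|(\xi,\zeta)\|_{H^{12}} .
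$$
The last factor is small, so $\xi=\zeta=0$. This proves Theorem \ref{teo2}.
\end{proof}

\section{Appendix}

We first record an estimate for the kernel. Let $x$ and $x'$ have coordinates $(s,z)$ and $(s+h,z')$, with $|h|\le h_0$ small, and identify the two normal planes by means of the frame. Then $x-x'=R_0+R_1$, where
$$
R_0=-\ell h\,\bt+z-z',\qquad R_1=h^2E_0+h\,E_1z',
$$
and $E_0,E_1$ are smooth in $(s,h,\tau)$. For small $h_0$ and $z'$ we have $|R_1|\le\frac12|R_0|$. Therefore
\begin{equation}\label{kernel}
|K(x-x')-K(R_0)|\le C\,\frac{|h|+|z'|}{h^2+|z-z'|^2},\qquad \int_\R K(R_0)\,\ell\,dh=\frac{z-z'}{2\pi|z-z'|^2}.
\end{equation}
The integral in $h$ of the first bound is at most $C\big(|\log|z-z'||+|z'|/|z-z'|\big)$. Derivatives in $s$ and $\tau$ at fixed $h$ preserve the form of $R_0$ and $R_1$, so they preserve the first bound. The part $|h|>h_0$ of a Biot--Savart integral is smooth and bounded.

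\begin{proof}[Proof of Lemma \ref{curve}]
Estimate \eqref{c1} and its derivatives follow from \eqref{kernel} with $z'=0$, since $\bt'\,dl'=(\bt+O(h))\,\ell\,dh$.

For \eqref{c2}, let $h$ be arclength. Put $Y=\gamma(s)-x'$ and $P=|Y|^2+|z|^2$. Then
$$
P=h^2+|z|^2+O(h^4),\qquad Y\cdot z=-\tfrac12h^2\,\bk\cdot z+O(|z||h|^3).
$$
The integrand of $4\pi u_\Gamma$ is
$$
\bt'\times(Y+z)\Big[P^{-3/2}-3(Y\cdot z)P^{-5/2}+O\big(|z|^2h^4P^{-7/2}\big)\Big].
$$
We examine its terms on $|h|\le h_0$. The part $|h|>h_0$ differs by $O(|z|)$ from its value at $z=0$.

By \eqref{taylor}, the components of $\bt'\times Y$ along $\bt$ and $\bk$ are $O(|h|^3)$. In these components we may replace $P^{-3/2}$ by $|Y|^{-3}$, with an error $O(|z|)$ after integration. This produces $w^\Gamma$ and $q^\Gamma$.

The term $(\bt'\times z)P^{-3/2}$ has zero average over the circle. Its component along $\bt$ is odd in $h$, up to an error $O(h^2|z|P^{-3/2})$. So that component integrates to $O(|z||\log|z||)$.

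The term $-3(\bt'\times z)(Y\cdot z)P^{-5/2}$ equals $\frac32(\bt\times z)(\bk\cdot z)h^2P^{-5/2}$, up to $O(|z|^2|h|^3P^{-5/2})$. This main part is orthogonal to $\bt$. Its average is parallel to $\bt\times\bk$, hence orthogonal to $\bk$.

All the remaining terms integrate to $O(|z||\log|z||)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{core}]
Let $\pi$ be the projection of a tube onto its curve. Integrating along normal segments, we write $\varphi\cdot dx$ as the sum of $\pi^*(\varphi\cdot dx)$, an exact form, and a form of size $O(|z|\,\|\varphi\|_{C^1})$. Against $\omega$, the first gives $\kappa_i\int_{\Gamma_i}\varphi\cdot\bt$ and the second gives zero. Since $\int|z||\omega|\lesssim\ve$, we obtain \eqref{flat}.

For the second bound in \eqref{near}, we apply \eqref{flat} to the Biot--Savart kernel, cut off within distance $|z|/2$ of $x$. In the periodic case we sum this kernel over the periods. Its $C^1$ norm is at most $C|z|^{-3}$. In the ball that was removed we have $|\omega|\lesssim\ve^2|z|^{-4}$, so that ball contributes $\lesssim\ve^2|z|^{-3}$.

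We turn to the first bound in \eqref{near}. The other tubes contribute $\lesssim1$. By \eqref{A}, the part $\Omega-\Omega^0$ contributes
$$
\lesssim1+\ve^{b-1}\int\frac{\langle y'\rangle^{-3}}{|y-y'|}\,dy'\lesssim1+\frac{\ve^b}{\ve+|z|}.
$$
In the part $\Omega^0$ we freeze the density, the frame and the volume element at $h=0$, and we replace $K(x-x')$ by $K(R_0)$. This gives $\ve^{-1}v$. By \eqref{A} and \eqref{kernel}, the error is
$$
\lesssim\int\langle y'\rangle^{-4}\Big(1+\big|\log|y-y'|\big|+\frac{\langle y'\rangle}{|y-y'|}\Big)dy'\lesssim1 .
$$

In case (B) we apply the last computation to the whole of $\Omega$, with $h$ and $y-y'$ as variables of integration. Derivatives in $(y,s,\tau)$ then fall either on $\Omega$ or on the coefficients of $R_0$ and $R_1$. A derivative in $y$ leaves $R_0$ unchanged and changes $R_1$ by $O(\ve|h|)$. So the same bound holds for every derivative of the error. Finally, replacing $\Omega$ by $\Omega^0$ in the planar integral changes it by $\OO(\ve)$.
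\end{proof}

\begin{proof}[Proof of Lemma \ref{average}]
Suppose that in some coordinates $X_0$ takes the form
$$
\delta^2\dot I=a_1+f_1,\qquad \delta^2\dot\vartheta=a_2+f_2,\qquad \delta\dot\sigma=a_3+f_3 .
$$
Here the $a_i$ do not depend on $\vartheta$, and $a_1=\OO(\delta)$, $a_2=\nu+\OO(\delta)$, $a_3=\OO(1)$. The $f_i$ have zero mean in $\vartheta$ and are $\OO(\delta^n)$. By \eqref{fast} this holds with $n=1$ in the coordinates $(r,\theta,s)$.

We have $\delta^2(\pp_t+X_0)=a_2\pp_\vartheta+\OO(\delta)\cdot(\pp_I,\pp_\vartheta,\pp_\sigma,\pp_\tau)$. Let $\pp_\vartheta^{-1}$ denote the primitive with zero mean.

We first replace $I$ by $I-a_2^{-1}\pp_\vartheta^{-1}f_1$. Since $a_1=\OO(\delta)$, the new $f_1$ is $\OO(\delta^{n+1})$. The new $f_2$ and $f_3$ are still $\OO(\delta^n)$.

With these new functions, we then replace $\vartheta$ by $\vartheta-a_2^{-1}\pp_\vartheta^{-1}f_2$ and $\sigma$ by $\sigma-\delta a_2^{-1}\pp_\vartheta^{-1}f_3$. This leaves $I$ unchanged and shifts $\sigma$ by $\OO(\delta^{n+1})$. So all three $f_i$ become $\OO(\delta^{n+1})$.

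Each change of variables is close to the identity, and moves the boundary of the annulus by $\OO(\delta)$. We stop at $n=5$.
\end{proof}

\end{document}
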